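\documentclass[11pt]{article}

\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\vr}{\operatorname{vr}}
\newcommand{\ovr}{\operatorname{ovr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\norm}[1]{\left\|#1\right\|}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\bf Sharp Dimension-Free Bounds for the Mean Gauge\\
and the Mean Width in Terms of Volume Ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
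Let $\vr(K)$ and $\ovr(K)$ be the volume ratios of a convex body
$K\subset\R^n$, not necessarily symmetric, with respect to its John and
L\"owner ellipsoids. We prove that $K$ has an affine image, with the volume
of the Euclidean unit ball, for which
\[
 M(K)\leq C\sqrt{\log(e\vr(K))}
 \qquad\text{and}\qquad
 M^*(K)\leq C\sqrt{\log(e\ovr(K))}.
\]
Consequently,
\[
 M(K)M^*(K)\leq C\sqrt{\log(e\vr(K))\,\log(e\ovr(K))}.
\]
The dimension does not appear, and all three estimates are sharp. They
contain the optimal $O(\log n)$ bound of Bizeul and the optimal reverse
Urysohn inequality. They also strengthen Pisier's bound by the logarithm of
the distance to the Euclidean ball, and extend it to non-symmetric bodies.
The proof studies the nearest point of $K$ to a Gaussian vector whose
covariance is a logarithm of the two ellipsoids. It uses neither the slicing
theorem nor $K$-convexity.
\end{abstract}

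\section{Introduction}

Let $K\subset\R^n$ be a convex body with the origin in its interior. We
write $\norm{\cdot}_K$ for its gauge and $h_K$ for its support function, and
set
\[
 M(K)=\int_{\Sph^{n-1}}\norm{u}_K\,d\sigma(u),
 \qquad
 M^*(K)=\int_{\Sph^{n-1}}h_K(u)\,d\sigma(u),
\]
with $\sigma$ the uniform probability measure on the sphere. No symmetry is
assumed. Throughout, $G$ is a standard Gaussian vector, so that
\begin{equation}\label{eq:polar}
 \E\norm{G}_K=M(K)\,\E|G|,
 \qquad
 \E h_K(G)=M^*(K)\,\E|G|,
 \qquad
 \E|G|\asymp\sqrt n.
\end{equation}
The letters $c,C$ denote positive absolute constants, and a position of $K$
is an invertible affine image of it.

If $|K|=|B_2^n|$, then both $M(K)$ and $M^*(K)$ are at least one. The
$MM^*$-problem asks for a position in which both are small. For symmetric
bodies, the work of Figiel and Tomczak-Jaegermann \cite{FT} and Pisier's
estimate of the $K$-convexity constant \cite{PisierBook} give a position
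with
\begin{equation}\label{eq:Pisier}
 M(K)M^*(K)\leq C\log(e\,d_K),
\end{equation}
where $d_K$ is the Banach--Mazur distance from $K$ to $B_2^n$. For general
bodies, the worst case was settled only recently. In isotropic position,
rescaled so that $|K|=|B_2^n|$, one has
\begin{equation}\label{eq:known}
 M(K)\leq C\sqrt{\log(en)},
 \qquad
 M^*(K)\leq C\sqrt{\log(en)}.
\end{equation}
The first estimate is due to Bizeul and Klartag \cite{BK}, in combination
with Letwin's third-moment bound \cite{Letwin}, and the second to Bizeul
\cite{Bizeul}. Paouris and Pathak \cite{PP} obtained the optimal mean-width
bound in another position. Brazitikos and Pandis \cite{BP} gave geometric
proofs of \eqref{eq:known}, with $\log n$ in place of $\sqrt{\log n}$, based
on the slicing theorem. Brazitikos \cite{Brazitikos} derived estimates in
several classical positions from a quantitative Gaussian comparison.

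The bounds \eqref{eq:known} are the same for all bodies, and it is natural
to ask which feature of $K$ is responsible for each logarithm. We show that
each of them is controlled by a volume ratio. Recall that
\[
 \vr(K)=\min_{\mathcal E\subseteq K}
 \left(\frac{|K|}{|\mathcal E|}\right)^{1/n},
 \qquad
 \ovr(K)=\min_{\mathcal E\supseteq K}
 \left(\frac{|\mathcal E|}{|K|}\right)^{1/n},
\]
where $\mathcal E$ runs over ellipsoids with arbitrary centers. Our main
result, Theorem~\ref{thm:main}, states that every convex body has a position
with $|K|=|B_2^n|$ in which
\begin{equation}\label{eq:intro-main}
 M(K)\leq C\sqrt{\log(e\vr(K))}
 \qquad\text{and}\qquad
 M^*(K)\leq C\sqrt{\log(e\ovr(K))}.
\end{equation}
In particular,
\begin{equation}\label{eq:intro-product}
 M(K)M^*(K)\leq C\sqrt{\log(e\vr(K))\,\log(e\ovr(K))}.
\end{equation}
The definitions alone give $M(K)\leq\vr(K)$ in John position and
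$M^*(K)\leq\ovr(K)$ in L\"owner position. Thus \eqref{eq:intro-main} replaces
each ratio by the square root of its logarithm, and does so in a single
position.

Since $\vr(K)\ovr(K)\leq d_K\leq n$, we recover the existence of a position
satisfying \eqref{eq:known}, and we obtain \eqref{eq:Pisier} for all convex
bodies. Even for symmetric bodies, \eqref{eq:intro-product} is stronger than
\eqref{eq:Pisier}. If one ratio is bounded, it gives
$MM^*\leq C\sqrt{\log(en)}$; this covers all spaces of bounded cotype-$2$
constant and their duals. If both ratios are bounded, then $MM^*$ is bounded,
although $d_K$ may be as large as $\sqrt{n/\log n}$. We know of no earlier
bound for $MM^*$ in terms of the two ratios alone.

Two limitations should be stated. The position is not the isotropic one, and
\eqref{eq:intro-main} is false there (Remark~\ref{rem:isotropic}). Moreover,
when both ratios are powers of $n$, \eqref{eq:intro-product} gives only
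$\log n$. This is optimal for general bodies, but we do not decide whether
symmetry allows a better bound in that regime.

We now describe the proof. Let $\Pi_K$ be the nearest-point map onto $K$, and
decompose a Gaussian vector $Z$ with covariance $\Sigma$ as
\[
 Z=X+Y,
 \qquad X=\Pi_K(Z).
\]
Then $X\in K$ and $h_K(Y)=\ip{X}{Y}\leq|Z|^2/4$. It therefore suffices to show
that each of $X$ and $Y$ dominates a multiple of $G$ in the convex order, up
to a harmless error. In Section~\ref{sec:position} we choose a position in
which both summands are centered and have mean derivative $\frac12\Id$.

The difficulty is that a volume ratio controls only the average of the
logarithms of the semiaxes of an ellipsoid. A small proportion of the axes
may be extremely bad, and the error must be correspondingly small along them.
In Section~\ref{sec:comparison} we prove a comparison in which the error can
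be measured with the weight $e^{a\Sigma}$. Since the cost of the
decomposition is only $\Tr\Sigma$, we may take $\Sigma$ to be a logarithm of
the two ellipsoids. Its trace is then a logarithmic determinant, and this is
how the volume ratios enter in Section~\ref{sec:main}.

Several ingredients have precedents. The decomposition $Z=X+Y$ is Moreau's
\cite{Moreau}. The closest work in method is \cite{Duality}, where the
position of a normed space is chosen by a Gaussian normalization of its
duality map, with a weight that may depend continuously on the position.
Proposition~\ref{prop:position} is a statement of the same kind for
nearest-point maps. The passage from a lower bound on the covariation of a
martingale to a Gaussian comparison follows Eldan and Lehec \cite{EL} and
Bizeul and Klartag \cite{BK}. A comparison for log-concave vectors with an
exponentially small error, of the same size in all directions, is proved in
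\cite{Brazitikos}. The symmetry of a tensor of third derivatives is a key
tool in \cite{CK,Letwin}, and scale-by-scale eigenvalue counting by the
min--max principle is used in \cite{BP}. The new points are the
direction-dependent estimates in Propositions~\ref{prop:count} and
\ref{prop:comparison}, and the logarithmic choice of $\Sigma$.

\section{A balanced position}\label{sec:position}

The maps $\Id-\Pi_K$ and $\Pi_K$ are the gradients of the convex functions
$\frac12\dist(z,K)^2$ and $\frac12|z|^2-\frac12\dist(z,K)^2$, and both are
$1$-Lipschitz. Their derivatives are therefore, almost everywhere, symmetric
matrices between $0$ and $\Id$.

Let $Z\sim N(0,\Sigma)$, and put $X=\Pi_K(Z)$ and $Y=Z-X$. Since $Y$ is an
outer normal to $K$ at $X$,
\begin{equation}\label{eq:normal}
 h_K(Y)=\ip{X}{Y}\leq\frac{|Z|^2}{4},
 \qquad
 \E h_K(Y)\leq\frac14\Tr\Sigma.
\end{equation}
We call $K$ \emph{balanced} for $\Sigma$ if
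\[
 \E\Pi_K(Z)=0,
 \qquad
 \E D\Pi_K(Z)=\tfrac12\Id.
\]
The first condition alone implies that $\E Y=0$ and $0\in K$, and hence that
$|X|,|Y|\leq|Z|$.

\begin{proposition}\label{prop:position}
Let $K_0\subset\R^n$ be a convex body. Suppose that $S\mapsto\Sigma(S)$ is a
continuous map on the space of symmetric matrices such that, for some
$C_0<\infty$,
\[
 \Id\preceq\Sigma(S)\preceq C_0\bigl(1+\norm{S}_{HS}\bigr)\Id.
\]
Then there are $S$ and $z\in\R^n$ such that $e^{-S}K_0-z$ is balanced for
$\Sigma(S)$.
\end{proposition}

\begin{proof}
After a translation, $r_0B_2^n\subseteq K_0\subseteq R_0B_2^n$ for some
$r_0,R_0>0$. Fix $S$, let $Z\sim N(0,\Sigma(S))$, and consider
\[
 z\longmapsto\tfrac12\E\dist(z+Z,e^{-S}K_0)^2.
\]
This function is smooth and coercive. It is strictly convex, because $Z$ has
a positive density and the squared distance to a bounded set is not affine on
any line. Its unique minimizer $z(S)$ is locally bounded in $S$, and hence
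continuous. Set $K=e^{-S}K_0-z(S)$. The first-order condition reads $\E Y=0$,
so $\E X=0$. By Gaussian integration by parts,
\[
 J(S):=\E D\Pi_K(Z)=\E\bigl[X\otimes\Sigma(S)^{-1}Z\bigr].
\]
Thus $J$ is continuous, and $0\preceq J\preceq\Id$. It remains to solve
$J(S)=\frac12\Id$.

Let $v$ be a unit eigenvector of $S$ with eigenvalue $\lambda$. Write
$\Sigma=\Sigma(S)$ and $\zeta=\ip{\Sigma^{-1}Z}{v}$, which is a centered
Gaussian variable of variance at most one. The body $K$ contains the origin
and has width at most $2R_0e^{-\lambda}$ in the direction $v$. Therefore
\begin{equation}\label{eq:thin}
 \ip{Jv}{v}=\E\bigl[\ip{X}{v}\zeta\bigr]\leq2R_0e^{-\lambda}.
\end{equation}
On the other hand, $K$ contains the points $p_\pm=-z(S)\pm r_0e^{-\lambda}v$.
The variables $h_K(Y)-\ip{Y}{p_\pm}$ are non-negative, and each has mean at
most $\frac14\Tr\Sigma$ by \eqref{eq:normal}. Taking their difference gives
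\[
 \E|\ip{Y}{v}|\leq\frac{e^{\lambda}}{4r_0}\Tr\Sigma.
\]
By Cauchy--Schwarz and $|Y|\leq|Z|$,
\begin{equation}\label{eq:long}
 1-\ip{Jv}{v}
 =\E\bigl[\ip{Y}{v}\zeta\bigr]
 \leq\bigl(\E|\ip{Y}{v}|\bigr)^{1/2}\bigl(\E|Z|\zeta^2\bigr)^{1/2}
 \leq r_0^{-1/2}e^{\lambda/2}(\Tr\Sigma)^{3/4}.
\end{equation}

Now let $\norm{S}_{HS}=\rho$. Since $\Tr\Sigma\leq C_0n(1+\rho)$, for large
$\rho$ the estimates \eqref{eq:thin} and \eqref{eq:long} give
\[
 \lambda\bigl(\ip{Jv}{v}-\tfrac12\bigr)\leq-\frac{|\lambda|}{4}
 \qquad\text{whenever }|\lambda|\geq\frac{\rho}{4n}.
\]
For the other eigenvalues, the left-hand side is at most $|\lambda|/2$. Their
absolute values sum to at most $\rho/4$, whereas the absolute values of all
the eigenvalues sum to at least $\rho$. Hence
\[
 \Tr\Bigl[S\bigl(J(S)-\tfrac12\Id\bigr)\Bigr]
 \leq-\frac{3\rho}{16}+\frac{\rho}{8}<0.
\]
The continuous vector field $J-\frac12\Id$ thus points strictly inward on a
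sphere. By Brouwer's fixed-point theorem, it has a zero inside.
\end{proof}

\section{Smoothed derivatives and Gaussian comparison}
\label{sec:comparison}

In this section $\Sigma\succeq\Id$, $Z\sim N(0,\Sigma)$, and
$T\colon\R^n\to\R^n$ is a $1$-Lipschitz gradient of a convex function, with
\begin{equation}\label{eq:T}
 \E T(Z)=0,
 \qquad
 \E DT(Z)=\tfrac12\Id.
\end{equation}
If $K$ is balanced for $\Sigma$, then both $\Pi_K$ and $\Id-\Pi_K$ are such
maps. For $0\leq t\leq\frac12$, let $Z_t\sim N(0,\Sigma-t\Id)$ and define
\[
 T_t(u)=\E T(u+Z_t),
 \qquad
 H_t(u)=DT_t(u).
\]
The map $T_t$ is the gradient of a smooth convex function. Since $Z_t$ has a
positive density, \eqref{eq:T} shows that $0\prec H_t\preceq\Id$. If $Z_t$ is
independent of $G$, then $\sqrt t\,G+Z_t$ has the law of $Z$. Hence
$\E H_t(\sqrt t\,G)=\frac12\Id$.

We use two standard inequalities. The first is the Maurey--Pisier inequality
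\cite[Theorem~2.2]{PisierProb}. If $N$ is a smooth Lipschitz map from $\R^n$
to a finite-dimensional space, $\Psi$ is convex, and $G'$ is an independent
copy of $G$, then
\begin{equation}\label{eq:MP}
 \E\Psi\bigl(N(G)-\E N(G)\bigr)
 \leq\E\Psi\Bigl(\frac\pi2\sum_kG_k'\,\partial_kN(G)\Bigr).
\end{equation}
The second holds for deterministic symmetric matrices $A_k$; see
\cite[Lemmas~3.4 and~4.3]{Tropp}:
\begin{equation}\label{eq:Tropp}
 \E\Tr\exp\Bigl(\sum_kG_kA_k\Bigr)
 \leq\Tr\exp\Bigl(\frac12\sum_kA_k^2\Bigr).
\end{equation}

The first proposition says that $H_t$ rarely degenerates on the subspaces
where $\Sigma$ is large.

\begin{proposition}\label{prop:count}
Let $r\geq1$ and $0<t\leq\frac12$. Let $F$ be the span of the eigenvectors of
$\Sigma$ with eigenvalue at least $r$, and let $N(g)$ be the compression of
$H_t(\sqrt t\,g)$ to $F$. Then
\[
 \E\,\#\bigl\{i:\lambda_i(N(G))<\tfrac14\bigr\}
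 \leq n\exp\Bigl(-\frac{r}{160\,t}\Bigr).
\]
\end{proposition}

\begin{proof}
We work in an orthonormal eigenbasis $e_1,\dots,e_n$ of $\Sigma$, with
eigenvalues $\sigma_j$. Let $v\in F$ be a unit vector. Differentiating the
Gaussian density gives
\[
 \sqrt{\sigma_j-t}\;\partial_jH_t(u)v
 =\E\left[DT(u+Z_t)v\;\frac{\ip{Z_t}{e_j}}{\sqrt{\sigma_j-t}}\right].
\]
The scalar factors on the right are orthonormal. By Bessel's inequality,
\[
 \sum_{j=1}^n(\sigma_j-t)\,|\partial_jH_t(u)v|^2
 \leq\E|DT(u+Z_t)v|^2\leq1.
\]
Because $H_t$ is a Hessian, we have
$\ip{\partial_kH_tv}{e_j}=\ip{\partial_jH_tv}{e_k}$. Also,
$\sigma_j-t\geq r/2$ when $e_j\in F$. It follows that
\[
 \sum_{k=1}^n|P_F\,\partial_kH_t(u)v|^2
 =\sum_{j:\,e_j\in F}|\partial_jH_t(u)v|^2
 \leq\frac2r.
\]
Note that the sum on the left runs over all directions, including those of
small variance. We have shown that, at every point,
\[
 \sum_{k=1}^n(\partial_kN)^2\preceq\frac{2t}{r}\Id_F.
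\]
The trace of the exponential is convex on symmetric matrices. Hence
\eqref{eq:MP} and \eqref{eq:Tropp} give, for $s>0$,
\[
 \E\Tr\exp\bigl(s(\tfrac12\Id_F-N(G))\bigr)
 \leq n\exp\Bigl(\frac{\pi^2s^2t}{4r}\Bigr).
\]
Each eigenvalue below $\frac14$ contributes at least $e^{s/4}$ to this trace.
Choose $s=r/(2\pi^2t)$ and use $16\pi^2<160$.
\end{proof}

We deduce a Gaussian comparison with a weighted error.

\begin{proposition}\label{prop:comparison}
Let $a\geq1$, and let $A$ be a positive definite matrix with
$A^2\preceq e^{a\Sigma}$. There is a random vector $R$, defined jointly with
$Z$, such that $\E|AR|^2\leq n$ and
\[
 \E f\Bigl(\frac{c}{\sqrt a}\,G\Bigr)\leq\E f\bigl(T(Z)+R\bigr)
\]
for every convex Lipschitz function $f\colon\R^n\to\R$.
\end{proposition}

\begin{proof}
Set
\[
 \tau=\frac1{320\,a},
 \qquad b=\frac1{25},
 \qquad Q=e^{a\Sigma/2}.
\]
Let $W,W'$ be independent standard Brownian motions in $\R^n$. For
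$0<t\leq\tau$, write $H=H_t(W_t)$, and let $\Gamma_t$ be the positive part of
the symmetric matrix $Q(b\Id-H)Q$. We claim that
\begin{equation}\label{eq:Gamma}
 \E\Tr\Gamma_t\leq2n.
\end{equation}

Fix $\lambda\geq1$, and let $m(\lambda)$ be the number of eigenvalues of
$\Gamma_t$ exceeding $\lambda$. Applying $Q$ to the corresponding spectral
subspace, we get a subspace $V$ of dimension $m(\lambda)$ whose unit vectors
satisfy
\[
 \ip{Hv}{v}+\lambda|Q^{-1}v|^2<b.
\]
Let $F$ be the subspace of Proposition~\ref{prop:count} with
$r=\max\{1,a^{-1}\log\lambda\}$. On $F^\perp$ we have $Q^2\preceq\lambda\Id$.
Thus every unit vector $v\in V$ satisfies
\[
 |H^{1/2}v|<\tfrac15,
 \qquad
 |P_{F^\perp}v|\leq\sqrt\lambda\,|Q^{-1}v|<\tfrac15.
\]
Since $H\preceq\Id$, we obtain $|H^{1/2}P_Fv|<\frac25$, while
$|P_Fv|^2>\frac{24}{25}$. So $P_F$ is injective on $V$, and the Rayleigh
quotient of $H$ is less than $\frac16$ on $P_FV$. By the min--max principle
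and Proposition~\ref{prop:count},
\[
 \E\,m(\lambda)\leq ne^{-r/(160\tau)}=ne^{-2ar}\leq n\lambda^{-2}.
\]
Integrating over $\lambda$, and using $m(\lambda)\leq n$ for $\lambda<1$,
proves \eqref{eq:Gamma}.

Put $E_t=Q^{-1}\Gamma_tQ^{-1}$. This matrix is positive semidefinite and
satisfies $E_t\succeq b\Id-H$. As $H^2\succeq2bH-b^2\Id$,
\begin{equation}\label{eq:covariation}
 H^2+2bE_t\succeq b^2\Id.
\end{equation}
Define
\[
 R_t=\int_0^t(2bE_s)^{1/2}\,dW_s',
 \qquad R=R_\tau.
\]
By $A^2\preceq Q^2$, the It\^o isometry and \eqref{eq:Gamma},
\[
 \E|AR|^2\leq\E|QR|^2=2b\int_0^\tau\E\Tr\Gamma_t\,dt\leq n.
\]

We have $\partial_tT_t+\frac12\Delta T_t=0$ and $T_0(0)=0$. Hence
\[
 U_t=T_t(W_t)+R_t=\int_0^tH_s(W_s)\,dW_s+R_t
\]
is a martingale starting at zero. Its covariation has a bounded density, which
is at least $b^2\Id$ by \eqref{eq:covariation}. The function
$f_t(y)=\E f(y+b\sqrt{\tau-t}\,G)$ is convex and Lipschitz in $y$, and solves
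$\partial_tf_t+\frac12b^2\Delta f_t=0$. It\^o's formula therefore shows that
$f_t(U_t)$ is a submartingale, and so
\[
 \E f(b\sqrt\tau\,G)\leq\E f\bigl(T_\tau(W_\tau)+R\bigr).
\]
Finally, realize $Z$ as $W_\tau+Z_\tau$, with $Z_\tau$ independent of
$(W,W')$. Then $T_\tau(W_\tau)=\E[T(Z)\mid W,W']$, and Jensen's inequality
completes the proof.
\end{proof}

To estimate volumes and determinants, we also need a comparison without an
error term.

\begin{proposition}\label{prop:volume}
For every lower semicontinuous convex function $f\colon\R^n\to[0,\infty]$,
\[
 \int_{\R^n}e^{-f(x)}\,dx\geq\exp\bigl(-Cn-\E f(T(Z))\bigr).
\]
\end{proposition}

\begin{proof}
Let $t_j=2^{-j}$ for $j\geq1$, and define
\[
 \Psi(g)=\sum_{j\geq1}2^{-j}\,T_{t_j}(\sqrt{t_j}\,g),
 \qquad
 D\Psi(g)=\sum_{j\geq1}2^{-3j/2}H_{t_j}(\sqrt{t_j}\,g).
\]
Both series converge locally uniformly. The derivative is positive definite,
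so $\Psi$ is injective. Jensen's inequality gives
$\E f(T_t(\sqrt t\,G))\leq\E f(T(Z))$ for every $t$, and hence
\[
 \E f(\Psi(G))\leq\E f(T(Z)).
\]
Let $m_j$ be the number of eigenvalues of $D\Psi(G)$ below
$\frac14 2^{-3j/2}$. Keeping only the $j$-th summand and applying
Proposition~\ref{prop:count} with $r=1$, we get $\E m_j\leq ne^{-2^j/160}$.
Consequently,
\[
 -\E\log\det D\Psi(G)\leq Cn+C\sum_{j\geq1}\E m_j\leq Cn.
\]
The standard Gaussian density is at most one. A change of variables and
Jensen's inequality now give
\[
 \int_{\R^n}e^{-f}
 \geq\E\bigl[e^{-f(\Psi(G))}\det D\Psi(G)\bigr]
 \geq\exp\bigl(-\E f(T(Z))-Cn\bigr).
 \qedhere
\]
\end{proof}

\section{The mean-gauge and mean-width estimates}\label{sec:main}

\begin{theorem}\label{thm:main}
Every convex body $K_0\subset\R^n$ has an affine image $\widetilde K$, with
the origin in its interior and $|\widetilde K|=|B_2^n|$, such that
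\[
 M(\widetilde K)\leq C\sqrt{\log(e\vr(K_0))},
 \qquad
 M^*(\widetilde K)\leq C\sqrt{\log(e\ovr(K_0))}.
\]
\end{theorem}

\begin{proof}
Put
\[
 \alpha=\log(e\vr(K_0)),
 \qquad
 \beta=\log(e\ovr(K_0)),
 \qquad
 \gamma=\max\{\alpha,\beta\}.
\]
Let $\mathcal E_1$ and $\mathcal E_2$ be the origin-centered translates of the
John and L\"owner ellipsoids of $K_0$. For a symmetric matrix $S$, define
positive definite matrices $A=A(S)$ and $B=B(S)$ by
\[
 \sqrt n\,A^{-1}(B_2^n)=e^{-S}\mathcal E_1,
 \qquad
 \sqrt n\,B(B_2^n)=2e^{-S}\mathcal E_2,
\]
and set
\begin{equation}\label{eq:Sigma}
 \Sigma(S)=\frac1\gamma
 \log\bigl(e^{\gamma}\Id+A^{2\gamma/\alpha}+B^{2\gamma/\beta}\bigr).
\end{equation}
This map is continuous and satisfies $\Sigma(S)\succeq\Id$. The norms of $A$
and $B$ grow at most exponentially in $\norm{S}_{HS}$, so the norm of
$\Sigma(S)$ grows at most linearly. Proposition~\ref{prop:position} provides
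$S$ and a translate $K$ of $e^{-S}K_0$ which is balanced for
$\Sigma=\Sigma(S)$. We fix these, with the corresponding $A,B$ and $X,Y,Z$,
and write
\[
 \kappa=\frac1n\Tr\Sigma\geq1.
\]
Since $0\in K$, we have $K\subseteq K-K$. Thus, for some $z_0\in K$,
\begin{equation}\label{eq:sandwich}
 z_0+\sqrt n\,A^{-1}(B_2^n)\subseteq K\subseteq\sqrt n\,B(B_2^n).
\end{equation}
The powers $\alpha/\gamma$ and $\beta/\gamma$ are at most one, and hence
operator monotone. Therefore \eqref{eq:Sigma} implies
\begin{equation}\label{eq:weights}
 A^2\preceq e^{\alpha\Sigma},
 \qquad
 B^2\preceq e^{\beta\Sigma}.
\end{equation}

We first show that $\kappa$ is bounded by an absolute constant. We shall apply
Proposition~\ref{prop:volume} to four functions, using the identity
$\int e^{-\norm{x}_L}\,dx=n!\,|L|$ and the estimate
$|B_2^n|^{1/n}\asymp n^{-1/2}$.

Take $T=\Pi_K$, and let $f$ be zero on $K$ and infinite elsewhere. This gives
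$|K|\geq c^n$. Next, take $T=\Id-\Pi_K$ and $f=\kappa^{-1}h_{K-p}$, where $p$
is the Santal\'o point of $K$. By \eqref{eq:normal} and $\E Y=0$, we have
$\E f(Y)\leq n/4$. Hence $\kappa^nn!\,|(K-p)^\circ|\geq c^n$. Together with
the Blaschke--Santal\'o inequality $|K|\,|(K-p)^\circ|\leq|B_2^n|^2$, this
yields
\begin{equation}\label{eq:volK}
 c\leq|K|^{1/n}\leq C\kappa.
\end{equation}
By the definitions of $A$ and $B$, it follows that
\begin{equation}\label{eq:dets}
 (\det A)^{1/n}\leq C\vr(K_0),
 \qquad
 (\det B)^{1/n}\leq C\kappa\ovr(K_0).
\end{equation}

We also need to control the small eigenvalues of $A$ and $B$. From
\eqref{eq:sandwich}, \eqref{eq:normal} and $\E Y=0$, we obtain
\[
 \sqrt n\,\E|A^{-1}Y|\leq\E h_K(Y)\leq\frac{\kappa n}{4},
 \qquad
 |B^{-1}X|\leq\sqrt n.
\]
Moreover, $\E|X|$ and $\E|Y|$ are at most $\sqrt{\kappa n}$. Thus the norms
\[
 f_1(u)=\frac{\sqrt n}{\kappa}\bigl|(\Id+A^{-2})^{1/2}u\bigr|,
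 \qquad
 f_2(u)=\frac{\sqrt n}{\kappa}\bigl|(\Id+B^{-2})^{1/2}u\bigr|
\]
satisfy $\E f_1(Y)\leq2n$ and $\E f_2(X)\leq2n$.
Proposition~\ref{prop:volume} gives
\begin{equation}\label{eq:small}
 \det(\Id+A^{-2})\leq(C\kappa)^{2n},
 \qquad
 \det(\Id+B^{-2})\leq(C\kappa)^{2n}.
\end{equation}
Since $\det(\Id+A^2)=(\det A)^2\det(\Id+A^{-2})$, and likewise for $B$, the
estimates \eqref{eq:dets} and \eqref{eq:small} imply
\begin{equation}\label{eq:logdet}
\begin{aligned}
 \log\det(\Id+A^2)&\leq Cn(\alpha+\log\kappa),\\
 \log\det(\Id+B^2)&\leq Cn(\beta+\log\kappa).
\end{aligned}
\end{equation}

For positive semidefinite matrices $U,V$, one has
$\det(\Id+U+V)\leq\det(\Id+U)\det(\Id+V)$. Also, $1+x^q\leq(1+x)^q$ for
$x\geq0$ and $q\geq1$. Taking the trace in \eqref{eq:Sigma}, we therefore get
\[
 \kappa n
 \leq n+\frac1\alpha\log\det(\Id+A^2)+\frac1\beta\log\det(\Id+B^2).
\]
By \eqref{eq:logdet} and $\alpha,\beta\geq1$, this gives
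$\kappa\leq C(1+\log\kappa)$. In view of \eqref{eq:volK}, we conclude that
\begin{equation}\label{eq:kappa}
 \kappa\leq C,
 \qquad
 |K|^{1/n}\asymp1.
\end{equation}

We now estimate the mean width. By \eqref{eq:weights}, we may apply
Proposition~\ref{prop:comparison} to $T=\Id-\Pi_K$, with $a=\beta$ and the
matrix $B$. By \eqref{eq:sandwich}, $h_K(u)\leq\sqrt n\,|Bu|$. Hence
\begin{equation}\label{eq:width}
 \frac{c}{\sqrt\beta}\,\E h_K(G)
 \leq\E h_K(Y)+\sqrt n\,\E|BR|
 \leq\frac{\kappa n}{4}+n
 \leq Cn.
\end{equation}

For the mean gauge, let $K'=K-z_0/2$. Convexity and \eqref{eq:sandwich} give
\[
 K'\supseteq\tfrac12K+\tfrac12\sqrt n\,A^{-1}(B_2^n).
\]
Since $0\in K$, the origin is interior to $K'$, and
\[
 \norm{x+u}_{K'}\leq2+\frac{2|Au|}{\sqrt n},
 \qquad x\in K,\ u\in\R^n.
\]
Apply Proposition~\ref{prop:comparison} to $T=\Pi_K$, with $a=\alpha$ and the
matrix $A$, and denote the error vector by $R'$. We obtain
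\begin{equation}\label{eq:gauge}
 \frac{c}{\sqrt\alpha}\,\E\norm{G}_{K'}
 \leq\E\norm{X+R'}_{K'}\leq4.
\end{equation}

The mean width is invariant under translations. Thus \eqref{eq:polar},
\eqref{eq:width} and \eqref{eq:gauge} give
\[
 M(K')\leq C\sqrt{\alpha/n},
 \qquad
 M^*(K')\leq C\sqrt{\beta n}.
\]
Finally, let $\widetilde K=(|B_2^n|/|K|)^{1/n}K'$. By \eqref{eq:kappa}, the
scaling factor is of order $n^{-1/2}$, and the theorem follows.
\end{proof}

\begin{remark}[Sharpness]\label{rem:sharp}
The cube shows that the first estimate in \eqref{eq:intro-main} cannot be
improved, and the cross-polytope does the same for the second. We show that
\eqref{eq:intro-product} is sharp along a family which runs from a section of
the cube to the simplex. Let $m$ be large, let $s\geq1$ be an integer such
that $s+1$ divides $m$, and put $n=m-1$. In the hyperplane
$H=\{x\in\R^m:\sum x_i=0\}$, consider
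\[
 K=\{x\in H:-1\leq x_i\leq s\text{ for all }i\}.
\]
Summing the inequalities $(x_i+1)(s-x_i)\geq0$ gives $|x|^2\leq ms$ on $K$.
Also, $K$ contains $[-1,1]^m\cap H$, which contains the unit ball of $H$ and
has volume at least $2^n$ by Vaaler's theorem \cite{Vaaler}. Hence
\[
 \vr(K)\leq m,
 \qquad
 \ovr(K)\leq C\sqrt s.
\]
We claim that every position of $K$ with the origin in its interior satisfies
\begin{equation}\label{eq:lower}
 MM^*\geq c\sqrt{\log m\,\log(s+1)}.
\end{equation}

Up to an orthogonal map, such a position is $Q(K-z)$, where $Q$ is positive
definite on $H$ and $z$ is interior to $K$. Put $q=\Tr Q/n$, and let $G$ be a
standard Gaussian vector in $H$. The average of the conjugates of $Q$ by
coordinate permutations is $q\Id_H$, so convexity gives
$\E h_K(QG)\geq q\,\E h_K(G)$. The body $K$ contains the vector which equals
$s$ on the $m/(s+1)$ largest coordinates of $G$ and $-1$ elsewhere. The usual
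estimate for Gaussian order statistics therefore yields
\[
 \E h_{Q(K-z)}(G)\geq c\,q\,m\sqrt{\log(s+1)}.
\]

Let $P$ be the orthogonal projection in $\R^m$ onto the span of the
eigenvectors of $Q$ with eigenvalue at most $8q$. Its corank is at most
$n/8+1\leq m/6$, so $P_{ii}>\frac12$ for all but at most $m/3$ indices. The
positive numbers $1+z_i$ sum to $m$, so at least half of them are at most $2$.
Thus at least $m/6$ indices have both properties. For each $i$, at most $16$
indices $j$ satisfy $P_{ij}\geq\frac14$. We can therefore select a set $I$ of
at least $cm$ such indices with $|Pe_i-Pe_j|^2\geq\frac12$ for distinct
$i,j\in I$. Since $Q^{-2}\succeq(8q)^{-2}P$ on $H$, Jensen's and Sudakov's
inequalities give
\[
 \E\norm{Q^{-1}G}_{K-z}
 \geq\frac1{8q}\,\E\norm{PG}_{K-z}
 \geq\frac1{16q}\,\E\max_{i\in I}\ip{-PG}{e_i}
 \geq\frac cq\sqrt{\log m}.
\]
Multiplying the last two displays proves \eqref{eq:lower}.
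\end{remark}

\begin{remark}[The isotropic position]\label{rem:isotropic}
Let $k=\lfloor n/\log n\rfloor$, and consider
\[
 K=\sqrt{n-k+2}\,B_2^{n-k}\times[-\sqrt3,\sqrt3]^k.
\]
Its uniform measure has identity covariance, and $|K|^{1/n}\asymp1$. It is
contained in $C\sqrt n\,B_2^n$, so $\ovr(K)\leq C$. It contains the ellipsoid
with $n-k$ semiaxes equal to $\sqrt{n-k+2}$ and $k$ semiaxes equal to
$\sqrt3$, so $\vr(K)\leq Cn^{k/(2n)}\leq C$. Nevertheless,
$\E\norm{G}_K\geq c\sqrt{\log n}$. Thus $MM^*\geq c\sqrt{\log n}$ in isotropic
position, whereas Theorem~\ref{thm:main} provides a position with
$MM^*\leq C$. Since $K$ has a $k$-dimensional cubical section,
$d_K\geq\sqrt k$, and \eqref{eq:Pisier} gives only $C\log n$.
\end{remark}

\begin{remark}[Cotype and covering numbers]
Let $K$ be the unit ball of an $n$-dimensional normed space $E$, and let
$C_2(E)$ be its cotype-$2$ constant. By the Bourgain--Milman theorem,
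$\vr(K)$ is bounded by a fixed power of $2C_2(E)$, and
$\ovr(K)\leq C\vr(K^\circ)$; see \cite{BM,PisierBook}. Hence
Theorem~\ref{thm:main} gives a position with
\[
 M(K)M^*(K)\leq
 C\sqrt{\log\bigl(eC_2(E)\bigr)\,
 \log\bigl(e\min\{C_2(E^*),n\}\bigr)}.
\]
For an arbitrary convex body in the position of Theorem~\ref{thm:main},
Sudakov's inequality and its dual, the latter applied to $K\cap(-K)$, give for
every $t>0$
\[
 \log N(K,tB_2^n)\leq\frac{Cn}{t^2}\log(e\ovr(K)),
 \qquad
 \log N(B_2^n,tK)\leq\frac{Cn}{t^2}\log(e\vr(K)).
\]
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bizeul}
P.~Bizeul, \emph{Optimal $MM^*$ bounds for convex bodies},
arXiv:2607.29458.

\bibitem{BK}
P.~Bizeul and B.~Klartag, preprint, 2026; see the accounts in
\cite{Bizeul,Brazitikos,BP}.

\bibitem{BM}
J.~Bourgain and V.~D.~Milman, \emph{New volume ratio properties for convex
symmetric bodies in $\R^n$}, Invent. Math. \textbf{88} (1987), 319--340.

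\bibitem{Brazitikos}
S.~Brazitikos, \emph{A quantitative reverse Harg\'e inequality and
applications in convex geometry}, arXiv:2612.43060.

\bibitem{BP}
S.~Brazitikos and C.~Pandis, \emph{Geometric bounds for the mean gauge and
the mean width in isotropic position}, arXiv:2608.07216.

\bibitem{CK}
Y.~Chen and B.~Klartag, \emph{Digesting the proof of the sharp thin-shell
inequality}, arXiv:2607.23307.

\bibitem{EL}
R.~Eldan and J.~Lehec, \emph{Bounding the norm of a log-concave vector via
thin-shell estimates}, in Geometric Aspects of Functional Analysis, Lecture
Notes in Math. 2116, Springer, 2014, 107--122.

\bibitem{FT}
T.~Figiel and N.~Tomczak-Jaegermann, \emph{Projections onto Hilbertian
subspaces of Banach spaces}, Israel J. Math. \textbf{33} (1979), 155--171.

\bibitem{Duality}
\emph{Gaussian normalization of duality maps and the distance to the dual},
arXiv:2612.15831.

\bibitem{Letwin}
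B.~Letwin, \emph{The KLS constant is $O(\log^{1/4}n)$}, arXiv:2607.24164.

\bibitem{Moreau}
J.-J.~Moreau, \emph{Proximit\'e et dualit\'e dans un espace hilbertien},
Bull. Soc. Math. France \textbf{93} (1965), 273--299.

\bibitem{PP}
G.~Paouris and R.~Pathak, \emph{Optimal mean width and metric entropy
estimates for convex bodies}, arXiv:2607.29522.

\bibitem{PisierProb}
G.~Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, in
Probability and Analysis, Lecture Notes in Math. 1206, Springer, 1986,
167--241.

\bibitem{PisierBook}
G.~Pisier, \emph{The Volume of Convex Bodies and Banach Space Geometry},
Cambridge University Press, 1989.

\bibitem{Tropp}
J.~A.~Tropp, \emph{User-friendly tail bounds for sums of random matrices},
Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem{Vaaler}
J.~D.~Vaaler, \emph{A geometric inequality with applications to linear
forms}, Pacific J. Math. \textbf{83} (1979), 543--553.

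\end{thebibliography}

\end{document}
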